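\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amscd,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lten}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\depth}{depth}

\title{Gaps in Tor over complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{rigidity of Tor, complete intersection, finite projective dimension, Koszul complex}
\subjclass[2020]{Primary 13D07; Secondary 13C40, 13D02, 13D22}

\begin{document}

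\begin{abstract}
Over a complete intersection of codimension $c$ containing a field, $c$ consecutive vanishing Tor modules force all later ones to vanish, provided one of the two modules has finite projective dimension. We prove that there is no other restriction. Let $\Pi$ be a finite set of nonnegative integers which contains $0$ and whose consecutive members differ by at most $c$. Over any field, we find two modules of finite projective dimension over a factorial complete intersection of $c$ quadrics whose Tor is nonzero exactly in the degrees belonging to $\Pi$. So the bound $c$ is sharp in every codimension, and no fixed number of consecutive vanishings suffices for all complete intersections. The proof uses a substitute for the Frobenius functor, available in every characteristic, to turn an approximate vanishing statement into an exact one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
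\tableofcontents

\section{Introduction}\label{sec:intro}

The subject of this paper is the vanishing of Tor over complete intersections. Local rings are commutative and Noetherian, and modules over them are finitely generated. Undefined terms from commutative algebra can be found in \cite{BH}, and those concerning differential graded (dg) modules in \cite{Av} and \cite{Ke}.

The homology of a Koszul complex over a local ring has no gaps: once it vanishes in one degree, it vanishes in all higher degrees. This property is called \emph{rigidity}. It passes to Tor over regular local rings \cite{Au,Li}. Epstein \cite[Theorem 5.2]{Ep} showed that Koszul complexes remain rigid when vanishing is weakened to vanishing up to tight closure. He also recorded \cite[\S5]{Ep} that Auslander's rigidity conjecture, for modules of finite projective dimension, was still undecided over complete intersections. Behind that conjecture stands a more precise question. For nonzero modules $M$ and $N$ over a local ring, call
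\[
\Pi(M,N)=\{\,i\geq 0 \mid \Tor_i(M,N)\neq 0\,\}
\]
the \emph{Tor pattern} of the pair. Which sets are Tor patterns, when the ring is a complete intersection of codimension $c$ and $M$ has finite projective dimension?

One restriction is known. If the ring contains a field, then consecutive members of $\Pi(M,N)$ differ by at most $c$. This is due to Lichtenbaum \cite{Li} for $c=1$ and follows in general by a method of Murthy \cite{Mu}; see Dao \cite[Corollary 6.8]{Dao}. The rigidity conjecture predicts that consecutive members always differ by $1$. Even granting its failure, one might hope that two consecutive vanishing Tor modules, or some other number independent of $c$, would be enough.

We show that the known restriction is the only one (Theorem~\ref{thm:main}). \emph{Every finite set of nonnegative integers that contains $0$, and whose consecutive members differ by at most $c$, is the Tor pattern of two modules of finite projective dimension over a complete intersection of codimension $c$.} The ring can be taken to be factorial, defined by quadrics, and to have any given residue field. In particular, in each codimension $c\geq 2$ there are such modules with
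\[
\Tor_1(M,N)=\cdots=\Tor_{c-1}(M,N)=0,\qquad \Tor_c(M,N)\neq 0 .
\]
Section~\ref{sec:serre} draws a consequence for depths of tensor products.

We keep one module fixed and build the other as a complex, in three stages. First, Section~\ref{sec:frob} introduces functors that raise some of the variables to a power, as the Frobenius functor does, but leave Tor against the fixed module unchanged. After applying one of them, any unwanted class can be removed by a mapping cone, at the price of $n$ new classes of a standard form. Second, Section~\ref{sec:approx} uses one of the $c$ equations to produce a module of finite length whose higher Tor is very small compared with its $\Tor_0$. Third, Section~\ref{sec:slots} uses the other $c-1$ equations to turn that large $\Tor_0$ into a supply of classes that cancel the standard ones. Section~\ref{sec:gaps} shows that the supply can be made to exceed the demand, and Section~\ref{sec:main} passes from complexes to modules.

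\subsection{Background on the generic complete intersection}
Fix a field $k$ and integers $n\geq c\geq 1$. Put
\[
S=k[u_1,\dotsc,u_n],\qquad Q=S[\,g_{ji}\mid 1\leq j\leq c,\ 1\leq i\leq n\,],\qquad f_j=\sum_{i=1}^n g_{ji}u_i .
\]
For a suitable monomial order the initial term of $f_j$ is $g_{jj}u_j$, so $f_1,\dotsc,f_c$ is a regular sequence. Let
\[
R=Q/(f_1,\dotsc,f_c),\qquad B=R/(u)R=k[g],\qquad \m=(u,g).
\]

As in \cite{AvB}, we replace $R$ by the Koszul dg algebra $E=Q\langle w_1,\dotsc,w_c\rangle$, where $w_j$ has degree $1$ and $\partial w_j=f_j$. A dg $E$-module is a complex of $Q$-modules with anticommuting square-zero operators $w_j$ of degree $1$ such that $\partial w_j+w_j\partial=f_j$. Complexes are indexed homologically, with $P[a]_i=P_{i-a}$. The word \emph{morphism} refers to the derived category. We use two standard facts \cite{Av,Ke}.

\begin{enumerate}
\item[Fact 1:] The quasi-isomorphism $E\to R$ induces an equivalence of derived categories, under which $B\Lten_E-$ corresponds to $B\Lten_R-$.
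\item[Fact 2:] A dg $E$-module whose homology is bounded below has a semifree resolution that is bounded below.
\end{enumerate}

For a dg $E$-module $P$, set
\[
T_i(P)=H_i(B\Lten_E P),\qquad t_i(P)=\dim_k T_i(P).
\]
Let $\D$ be the class of those $P$ whose total homology is finite-dimensional over $k$, is killed by a power of $\m$, and vanishes in negative degrees. For $P\in\D$, every $t_i(P)$ is finite, and $t_i(P)=0$ for $i<0$.

\section{Making do without a Frobenius endomorphism}\label{sec:frob}

A linear functional on $T_j(P)$ need not come from any map out of $P$. In this section we show that it does once the variables $u_i$ have been replaced by their powers (Proposition~\ref{prop:detect}).

\smallskip
\noindent\textit{Notation and conventions:} Let $E'$ and $E''$ be defined in the same way as $E$, using only the indices $j<c$ and only the index $j=c$ respectively. Thus $E=E'\otimes_S E''$. We write $T''_i$ and $t''_i$ for the invariants of dg $E''$-modules. Everything in this section holds over $E''$ as well, with the same proofs and with the same module $V$ defined below.

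\begin{definition}
A dg $E$-module $P$ is \emph{adapted} if it is bounded below and its underlying graded module is free over $S\otimes_k\Lambda$, where $\Lambda$ is the exterior algebra over $k$ on $w_1,\dotsc,w_c$. We write $\overline P=P/(u,w)P=B\otimes_E P$.
\end{definition}

\begin{lemma}\label{lem:adapted}
If $P$ is adapted, then $T_i(P)=H_i(\overline P)$.
\end{lemma}

\begin{proof}
Let $C$ be the cone of a bounded below semifree resolution of $P$. It is adapted and acyclic, and we must show that $\overline C$ is acyclic. Since $C$ is a bounded below complex of free $S$-modules, $C/uC$ is acyclic. On $C/uC$ the $w_j$ anticommute with $\partial$. Filtering by powers of $(w)$, we see that the kernel of $C/uC\to\overline C$ is built from finitely many complexes $\overline C[a]$ with $a\geq1$. So the lowest nonzero homology of $\overline C$, if there were one, would also be a homology module of $C/uC$.
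\end{proof}

We regard an $S$-module $Y$ as a dg $E$-module on which all $g_{ji}$ and $w_j$ act as zero. Tensor an $S$-free resolution of $Y$, over $k$, with the minimal semifree resolution of $k$ over $\Lambda$. The result is an adapted resolution of $Y$. The second factor has one generator in degree $0$ and none in degree $1$, so
\begin{equation}\label{eq:low}
T_0(Y)=Y/uY\quad\text{and}\quad T_1(Y)=\Tor^S_1(k,Y),\quad\text{naturally in }Y.
\end{equation}
One such module will be used throughout:
\[
V=S/(u_1^c,\dotsc,u_n^c).
\]
We have $T_0(V)=k$. The space $T_1(V)$ has a basis $y_1,\dotsc,y_n$, where $y_i$ is the image of a generator of $T_1(S/(u_i^c))\cong k$.

\begin{definition}
For $b\geq1$, let $S^{(b)}$ be the ring $S$, viewed as an $S$-algebra by $u_i\mapsto u_i^b$. For a dg $E$-module $P$, put
\[
\Phi_bP=S^{(b)}\otimes_S P .
\]
Here $u_i$ acts on the first factor, $\partial$ and $w_j$ act on the second, and $g_{ji}$ acts as $u_i^{b-1}\otimes g_{ji}$.
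\end{definition}

Since $f_j$ acts as $\sum_i u_i^b\otimes g_{ji}=1\otimes f_j$, this is again a dg $E$-module. As $S^{(b)}$ is finite and free over $S$, the functor $\Phi_b$ preserves quasi-isomorphisms, cones, shifts and the class $\D$. Also $\Phi_{b'}\Phi_b=\Phi_{b'b}$.

If $P$ is adapted, then so is $\Phi_bP$, and $\overline{\Phi_bP}=\overline P$ as complexes of $k$-vector spaces. By Lemma~\ref{lem:adapted} we may therefore make the identification
\begin{equation}\label{eq:same}
T_i(\Phi_bP)=T_i(P)\qquad(P\in\D).
\end{equation}
It is $k$-linear, natural in $P$, and compatible with composition of the functors $\Phi_b$.

\begin{prop}[Functionals come from morphisms]\label{prop:detect}
Let $P\in\D$, let $b\geq c+2$, and let $\lambda$ be a $k$-linear functional on $T_j(P)$. Then there is a morphism $\Phi_bP\to V[j]$ which induces
\[
\lambda\colon T_j(P)\to T_0(V)=k\qquad\text{and}\qquad 0\colon T_{j+1}(P)\to T_1(V).
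\]
\end{prop}

\begin{proof}
We may assume that $P$ is adapted. Choose a $k$-linear map $\tilde\lambda\colon\overline P_j\to k$ that kills boundaries and induces $\lambda$. Let $V^+=S/(u_1^{c+1},\dotsc,u_n^{c+1})$, and define
\[
\Phi_bP\longrightarrow V^+[j],\qquad s\otimes x\longmapsto \tilde\lambda(\overline x)\,s .
\]
This is well defined because $u_i^bV^+=0$. It is a chain map and it kills the images of the operators $w_1,\dotsc,w_c$. It also kills the images of the $g$'s, because $u_i^{b-1}V^+=0$. So it is a map of dg $E$-modules, and on $T_j$ it induces $\lambda$.

Compose it with the surjection $V^+\to V$. By \eqref{eq:low}, that surjection is an isomorphism on $T_0$ and zero on $T_1$.
\end{proof}

\section{Modules of finite length with very little higher Tor}\label{sec:approx}

In this section only the last equation is in play. We write $g_i$ for $g_{ci}$ and put $R''=S[g_1,\dotsc,g_n]/(f_c)$. For an $R''$-module $A$ we then have $T''_l(A)=\Tor_l^{R''}(R''/(u),A)$. The result of the section is the following; it will be proved after Lemma~\ref{lem:pure}.

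\begin{prop}\label{prop:approx}
For every $\varepsilon>0$ there is a nonzero $R''$-module $A$, finite-dimensional over $k$ and killed by a power of $(u,g)$, such that
\[
t''_l(A)\leq\varepsilon\, t''_0(A)\qquad\text{for all } l\geq1 .
\]
\end{prop}

The starting point is that the Betti numbers of a module of finite length over $S$ can be almost entirely concentrated in degrees $0$ and $1$. This use of pure resolutions is taken from Berkesch, Erman, Kummini and Sam \cite{BEKS}.

\begin{lemma}\label{lem:pure}
For every $\delta>0$ there is a nonzero graded $S$-module $G$ of finite length whose Betti numbers satisfy $\sum_i\beta_i\leq(2+\delta)\beta_0$.
\end{lemma}

\begin{proof}
By a theorem of Eisenbud and Schreyer \cite{ES}, valid over any field, for any integers $0=d_0<d_1<\dots<d_n$ there is a nonzero graded $S$-module of finite length whose $i$th syzygies are generated in degree $d_i$ for each $i$. The Herzog--K\"uhl formula \cite{HK} gives its Betti numbers:
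\[
\frac{\beta_i}{\beta_0}=\prod_{l\neq 0,i}\frac{d_l}{|d_l-d_i|}\qquad(1\leq i\leq n).
\]
Take the degrees $0,1,D,2D,\dotsc,(n-1)D$. As $D\to\infty$, the ratio $\beta_1/\beta_0$ tends to $1$, and $\beta_i/\beta_0$ tends to $0$ for each $i\geq2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Take $G$ as in Lemma~\ref{lem:pure} with $\delta=\varepsilon/2$, and an integer $m\geq4/\varepsilon$. Choose $\ell$ such that $u_i^\ell G=0$ for all $i$. Define
\[
b_m=1,\qquad b_a=\ell b_{a+1}+1\quad(1\leq a<m),
\]
and put
\[
G_a=S^{(b_a)}\otimes_S G,\qquad \fa_a=(u_1^{b_a-1},\dotsc,u_n^{b_a-1}).
\]
By flatness, $G_a$ has the same Betti numbers as $G$. Its minimal presentation matrix has entries in $(u_1^{b_a},\dotsc,u_n^{b_a})$. We note three consequences of these choices.
\begin{enumerate}[(i)]
\item $G_a/\fa_aG_a$ is free over $S/\fa_a$ on the $\beta_0$ generators of $G_a$.
\item The Koszul homology $H_1(u;G_a)$ is spanned by cycles with entries in $\fa_aG_a$. Indeed, it is spanned by the cycles $(u_i^{b_a-1}x_i)_i$ attached to the relations $\sum_iu_i^{b_a}x_i$.
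\item $\fa_aG_{a+1}=0$ for $a<m$.
\end{enumerate}

Since $G$ has finite length, $\beta_1\geq\beta_0$. So for each $a<m$ we can choose cycles $z_1,\dotsc,z_{\beta_0}$ with entries in $\fa_{a+1}G_{a+1}$ whose classes in $H_1(u;G_{a+1})$ are linearly independent. By (i) and (iii) there are $S$-linear maps
\[
g_i\colon G_a\longrightarrow G_a/\fa_aG_a\longrightarrow\fa_{a+1}G_{a+1}
\]
sending the $r$th generator of $G_a$ to the $i$th entry of $z_r$. Let $g_i$ be zero on $G_m$.

On $A=G_1\oplus\dots\oplus G_m$, any product of two of the $g_i$ is zero. Also $\sum_iu_ig_i=0$, because the $z_r$ are cycles. So $A$ is an $R''$-module, and $t''_0(A)=\dim_kA/uA=m\beta_0$.

By Tate \cite[Theorem 4]{Ta}, a free resolution of $R''/(u)$ is obtained from the Koszul complex on $u$, with basis $e_1,\dotsc,e_n$ in degree $1$, by adjoining a divided power variable $\tau$ of degree $2$ with $\partial\tau=\gamma:=\sum_ig_ie_i$. Filtering by the powers of $\tau$ gives a spectral sequence converging to $T''_*(A)$. Its first page consists of the spaces $H_q(u;A)\tau^{(a)}$, in total degree $q+2a$. Its first differential multiplies by $\gamma$ and lowers $a$ by one.

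We have $\dim_kH_q(u;A)=m\beta_q$. By construction, $\gamma\colon H_0(u;A)\to H_1(u;A)$ has rank $\varrho=(m-1)\beta_0$. So on the second page, the terms with $q=0$ and $a\geq1$ have dimension at most $m\beta_0-\varrho$, and those with $q=1$ have dimension at most $m\beta_1-\varrho$. Each $q$ contributes at most one term to a given total degree. Hence for $l\geq1$,
\[
t''_l(A)\leq m\sum_q\beta_q-2\varrho\leq\Bigl(\delta+\frac2m\Bigr)m\beta_0\leq\varepsilon\,t''_0(A).\qedhere
\]
\end{proof}

\section{Slots, and how to spend them}\label{sec:slots}

Proposition~\ref{prop:detect} lets us cancel a class in $T_j(P)$ against $T_0(V)$. The cone then acquires the classes $y_1,\dotsc,y_n$ in the same degree $j$, so nothing has been gained unless these can be cancelled too. This section names the resource that cancels them, shows how to use it, and then shows how to produce it.

\begin{definition}
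Let $P\in\D$ and $j\geq1$. A \emph{$j$-slot} of $P$ is a $k$-linear functional $\lambda$ on $T_{j+1}(P)$ with the following property. For every $b\geq c+2$ and every $1\leq i\leq n$, some morphism $\Phi_bP\to V[j]$ induces the map
\[
T_{j+1}(P)\longrightarrow T_1(V),\qquad x\longmapsto\lambda(x)\,y_i .
\]
The $j$-slots form a vector space, whose dimension we denote by $s_j(P)$.
\end{definition}

Three properties follow at once from the definition and \eqref{eq:same}.
\begin{enumerate}
\item[(S1)] A $j$-slot of $P$ is a $j$-slot of $\Phi_bP$, for every $b\geq 1$.
\item[(S2)] A $j$-slot of $P$ is a $(j+a)$-slot of $P[a]$, for every $a\geq0$.
\item[(S3)] A $j$-slot of $P$ pulls back, along any morphism $P'\to P$ in $\D$, to a $j$-slot of $P'$. In particular, $s_j(P\oplus P')\geq s_j(P)+s_j(P')$.
\end{enumerate}

\begin{prop}[Spending slots]\label{prop:spend}
Let $P\in\D$ and $j\geq1$, put $a=t_j(P)$, and suppose that $s_j(P)\geq na$. Then there is $P'\in\D$ such that
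\begin{enumerate}[\upshape(a)]
\item $t_i(P')=t_i(P)$ for $i<j$, and $t_j(P')=0$;
\item $t_i(P')\leq t_i(P)+a\,t_{i+1-j}(V)$ for $i>j$;
\item $s_i(P')\geq s_i(P)-a\,t_{i+1-j}(V)$ for $i>j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $b=c+2$. Choose linearly independent $j$-slots $\lambda_{ri}$, for $1\leq r\leq a$ and $1\leq i\leq n$. Adding up the morphisms they provide, we get a morphism $\Phi_bP\to V^a[j]$ which induces
\[
x\longmapsto\Bigl(\sum_i\lambda_{ri}(x)\,y_i\Bigr)_{r}
\]
on $T_{j+1}(P)$. This is a surjection onto $T_1(V)^a$. By Proposition~\ref{prop:detect}, we can add a further morphism which leaves this surjection unchanged and makes the map $T_j(P)\to T_0(V)^a$ bijective.

Complete the sum to an exact triangle $P'\to\Phi_bP\to V^a[j]\to P'[1]$. Since $j\geq1$, we have $P'\in\D$. The exact sequences
\[
T_{i+1}(P)\to T_{i+1-j}(V)^a\to T_i(P')\to T_i(P)\to T_{i-j}(V)^a
\]
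give (a) and (b). They also show that the image of $T_{i+1}(P')$ in $T_{i+1}(P)$ has codimension at most $a\,t_{i+1-j}(V)$. Together with (S1) and (S3), this gives (c).
\end{proof}

We turn to the production of slots. Let $\Lambda'$ be the exterior algebra over $k$ on $w_1,\dotsc,w_{c-1}$, with zero differential. For $1\leq h\leq c-1$, let $L_h$ be the cone of the map $\Lambda'[h]\to\Lambda'$ given by multiplication by $w_1\cdots w_h$. It is free over $\Lambda'$ on a generator $e$ of degree $0$ and a generator $e'$ of degree $h+1$.

For a dg $E''$-module $Y$, the complex $L_h\otimes_kY$ is a dg $E$-module on which $g_{ji}$ acts as zero for $j<c$. We have $\Phi_b(L_h\otimes_kY)=L_h\otimes_k\Phi_bY$. If $Y$ is adapted over $E''$, then $L_h\otimes_kY$ is adapted over $E$, and $\overline{L_h\otimes_kY}=(ke\oplus ke')\otimes_k\overline Y$. So for any $Y$ with homology bounded below,
\begin{equation}\label{eq:kunneth}
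T_l(L_h\otimes_kY)=\bigl(e\otimes T''_l(Y)\bigr)\oplus\bigl(e'\otimes T''_{l-h-1}(Y)\bigr).
\end{equation}
This decomposition is natural in $Y$ and compatible with \eqref{eq:same}.

\begin{prop}[Producing slots]\label{prop:produce}
Let $1\leq h\leq c-1$, and let $A$ be an $R''$-module which is finite-dimensional over $k$ and killed by a power of $(u,g)$. Then $L_h\otimes_kA\in\D$, and
\[
s_h(L_h\otimes_kA)\geq t''_0(A).
\]
\end{prop}

The proof rests on the case of the module $V$.

\begin{lemma}\label{lem:sigma}
For $1\leq h\leq c-1$ and $1\leq i\leq n$, there is a morphism
\[
\sigma_i\colon L_h\otimes_kV\to V[h]
\]
whose effect on $T_{h+1}$ is to kill $e\otimes T''_{h+1}(V)$ and to send $e'\otimes1$ to $y_i$.
\end{lemma}

\begin{proof}
We first resolve $L_h\otimes_kS$. Let $X$ be the dg algebra obtained from $E'$ by adjoining exterior variables $\xi_{jl}$ of degree $1$ with $\partial\xi_{jl}=g_{jl}$, for $j<c$ and $1\leq l\leq n$. The elements
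\[
v_j=w_j-\sum_lu_l\xi_{jl}\qquad(j<c)
\]
are cycles. Thus $X$ is the tensor product of the Koszul complex on the variables $g_{jl}$ with the exterior algebra on the $v_j$. So the map $X\to\Lambda'\otimes_kS$ which kills all $g_{jl}$ and $\xi_{jl}$ is a quasi-isomorphism, and it sends $v_j$ to $w_j$.

Let $Z$ be the cone of the map $X[h]\to X$ given by multiplication by $v=v_1\cdots v_h$. Then $Z\to L_h\otimes_kS$ is a quasi-isomorphism of bounded complexes of free $S$-modules. Hence $Z\otimes_SY\to L_h\otimes_kY$ is a quasi-isomorphism of dg $E$-modules, for every dg $E''$-module $Y$.

The quotient $X/(g,w)X$ is the exterior algebra over $S$ on the $\xi_{jl}$, with zero differential. Let $\epsilon\colon X\to S$ record the constant term in this quotient, and let $\eta\colon X\to S[h]$ record the coefficient of $\xi_{1i}\cdots\xi_{hi}$. Both are maps of dg $E'$-modules, and $\eta(v)=\pm u_i^h$. With a suitable sign, we therefore have a commutative square
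\[
\begin{CD}
X[h] @>{v}>> X\\
@V{\epsilon}VV @VV{\pm u_i^{c-h}\eta}V\\
S[h] @>{u_i^c}>> S[h].
\end{CD}
\]
On cones it induces a map $\theta\colon Z\to K_i[h]$, where $K_i$ is the Koszul complex on $u_i^c$ over $S$. Since $u_i^cV=0$, projection onto degree $0$ is a chain map $K_i\otimes_SV\to V$. Let $\sigma_i$ be the composite
\[
L_h\otimes_kV\simeq Z\otimes_SV\xrightarrow{\ \theta\otimes1\ }(K_i\otimes_SV)[h]\longrightarrow V[h].
\]

The summand $e\otimes T''_{h+1}(V)$ is the image of $T_{h+1}(X\otimes_SV)$. On $X\otimes_SV$, the map $\sigma_i$ is $u_i^{c-h}$ times a map of dg $E$-modules. As $c>h$ and $u_iB=0$, it induces zero on this summand.

The class $e'\otimes1$ is the image of the class with the same name in $T_{h+1}(Z\otimes_SS)$, under the map induced by $S\to V$. On $Z=Z\otimes_SS$, our composite is $\theta$ followed by the natural map $K_i[h]\to V[h]$. The connecting homomorphism of the cone $Z$ takes $e'\otimes1$ to a generator of $T_0(X)=k$, and $\epsilon$ is an isomorphism on $T_0$. Hence $\theta$ takes $e'\otimes1$ to a nonzero element of $T_1(K_i)=T_1(S/(u_i^c))\cong k$. Its image in $T_1(V)$ is a nonzero multiple of $y_i$, and it remains only to rescale $\sigma_i$.
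\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:produce}]
The homology of $L_h\otimes_kA$ is $H(L_h)\otimes_kA$, so this dg module lies in $\D$. Let $\mu$ be a functional on $T''_0(A)$. Using \eqref{eq:kunneth}, define a functional $\lambda$ on $T_{h+1}(L_h\otimes_kA)$ by
\[
\lambda(e\otimes x)=0,\qquad\lambda(e'\otimes x)=\mu(x).
\]
It is enough to show that $\lambda$ is an $h$-slot. Let $b\geq c+2$. Proposition~\ref{prop:detect}, applied over $E''$, gives a morphism $\Phi_bA\to V$ inducing $\mu$ on $T''_0$. By Lemma~\ref{lem:sigma} and the naturality of \eqref{eq:kunneth}, the composite
\[
\Phi_b(L_h\otimes_kA)=L_h\otimes_k\Phi_bA\longrightarrow L_h\otimes_kV\xrightarrow{\ \sigma_i\ }V[h]
\]
induces $x\mapsto\lambda(x)y_i$ on $T_{h+1}$.
\end{proof}

\noindent\emph{Note:} Let $A$ be as in Proposition~\ref{prop:approx}. Up to a small error, the classes of $L_h\otimes_kA$ lie in degrees $0$ and $h+1$, and its slots can clear degree $h$. This is where the codimension enters. The complex $L_h$ uses $h$ equations and $A$ uses one more, so $h$ can be at most $c-1$.

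\section{Complexes with prescribed gaps}\label{sec:gaps}

We now clear the unwanted degrees one at a time, from the bottom up. The slots for all degrees must be present from the start, because the complexes that carry them have unwanted classes of their own in low degrees. Proposition~\ref{prop:approx} makes those classes few enough for the count to close.

\begin{thm}\label{thm:complex}
Let $p\geq0$, and let $J$ be a subset of $\{1,\dotsc,p\}$ which does not contain $c$ consecutive integers. Then there is $P\in\D$ such that, for $0\leq i\leq p$,
\[
T_i(P)=0\quad\text{if and only if}\quad i\in J .
\]
\end{thm}

\begin{proof}
If $J$ is empty, take $P=\bigoplus_{j=0}^pV[j]$. Otherwise, put
\[
C=\max\{t_l(V)\mid l\leq p+1\},\qquad K=6C,\qquad\varepsilon=\Bigl(2\sum_{j\in J}K^j\Bigr)^{-1}.
\]
Note that $C\geq t_1(V)=n$. Let $A$ be given by Proposition~\ref{prop:approx} for this $\varepsilon$, and put $\rho=t''_0(A)$. Replacing $A$ by a direct sum of copies of itself, we may assume that $\rho\geq K$.

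For $j\in J$, let $a$ be the largest integer less than $j$ which is not in $J$, and let $h=j-a$. Then $a\geq0$, and $1\leq h\leq c-1$ by the hypothesis on $J$. Set
\[
P_j=(L_h\otimes_kA)[a].
\]
By Proposition~\ref{prop:produce} and (S2), we have $s_j(P_j)\geq\rho$. By \eqref{eq:kunneth},
\[
t_i(P_j)=t''_{i-a}(A)+t''_{i-j-1}(A).
\]
If $i\in J$ then $i\neq a$. So $t_i(P_j)\leq2\varepsilon\rho$, unless $i=j+1$, in which case $t_i(P_j)\leq\rho+2\varepsilon\rho$.

We begin with $P=\bigoplus_{j\in J}P_j^{\oplus K^j}$. For every $i\in J$ it satisfies
\begin{equation}\label{eq:start}
t_i(P)\leq K^{i-1}\rho+\rho\leq2K^{i-1}\rho,\qquad s_i(P)\geq K^i\rho .
\end{equation}
For $j=0,1,\dotsc,p$ in turn, we modify $P$ as follows. If $j\notin J$, replace $P$ by $P\oplus V[j]$. If $j\in J$, replace $P$ by the complex $P'$ of Proposition~\ref{prop:spend}. Step $j$ does not change $t_i(P)$ for $i<j$, and it leaves $t_j(P)=0$ exactly when $j\in J$. So the theorem follows once we know that the hypothesis of Proposition~\ref{prop:spend} holds whenever it is needed.

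\smallskip
\noindent\textbf{Claim:} The steps before step $j$ can be carried out, and after them
\begin{equation}\label{eq:claim}
t_i(P)\leq3K^{i-1}\rho,\qquad s_i(P)\geq(K-1)K^{i-1}\rho\qquad\text{for all }i\in J\text{ with }i\geq j .
\end{equation}

\smallskip
We use induction on $j$. The case $j=0$ follows from \eqref{eq:start}. Let $j>0$, let $j'<j$, and let $i\in J$ with $i\geq j$.

Suppose that $j'\in J$. Since $K-1\geq3n$, the Claim for $j'$ gives $s_{j'}(P)\geq n\,t_{j'}(P)$ just before step $j'$. So Proposition~\ref{prop:spend} applies. By its parts (b) and (c), step $j'$ raises $t_i$, and lowers $s_i$, by at most $3CK^{j'-1}\rho$.

Suppose that $j'\notin J$. Then step $j'$ does not lower $s_i$, and it raises $t_i$ by at most $C$. As $\rho\geq K$, this is again at most $3CK^{j'-1}\rho$.

Altogether, the steps before step $j$ raise $t_i$, and lower $s_i$, by at most
\[
3C\rho\sum_{j'=0}^{i-1}K^{j'-1}\leq6CK^{i-2}\rho=K^{i-1}\rho .
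\]
With \eqref{eq:start}, this proves \eqref{eq:claim}. We have also seen that the Claim for $j$ permits step $j$, so all the steps can be carried out.
\end{proof}

\section{Tor patterns and the rigidity conjecture}\label{sec:main}

A module $M$ is \emph{rigid} if, for every module $N$, the vanishing of $\Tor_i(M,N)$ implies that of $\Tor_j(M,N)$ for all $j\geq i$. Auslander \cite{Au} proved that all modules over an unramified regular local ring are rigid, and Lichtenbaum \cite{Li} removed the condition on ramification. The conjecture that every module of finite projective dimension is rigid appears in the list of Peskine and Szpiro \cite{PS}. Heitmann \cite{He} disproved it, over a ring that is not a complete intersection. Ma \cite{Ma} has recently disproved the conjectures on that list that had remained open.

Over a complete intersection of codimension $c$, Murthy \cite{Mu} showed that $c+1$ consecutive vanishing Tor modules force all later ones to vanish. For modules of infinite projective dimension this number cannot be lowered; see \cite{BJ} and the survey \cite{CW}. Huneke, Jorgensen and Wiegand \cite{HJW} and Dao \cite{Dao} lowered it to $c$ under various hypotheses, one of which is that a module have finite projective dimension. The main theorem of this paper says that in this case nothing more is true.

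\begin{thm}[Classification of Tor patterns]\label{thm:main}
Let $k$ be a field, let $c\geq1$, and let $\Pi$ be a finite set of nonnegative integers containing $0$. The following are equivalent.
\begin{enumerate}[\upshape(a)]
\item Consecutive members of $\Pi$ differ by at most $c$.
\item $\Pi=\Pi(M,N)$ for some modules $M$ and $N$, with $M$ of finite projective dimension, over a local complete intersection of codimension $c$ which contains a field.
\item $\Pi=\Pi(M,N)$ for some modules $M$ and $N$, both of finite projective dimension, over a factorial local complete intersection of codimension $c$ which is a localization of a finitely generated $k$-algebra and has residue field $k$.
\end{enumerate}
In \textup{(c)}, with $p=\max\Pi$, one may take the ring $R_\m$ for any $n\geq c+\max\{p,2\}$. The module $M$ may be taken to have projective dimension $p$, and to depend on $\Pi$ only through $p$.
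\end{thm}

We need two lemmas. The first is the known restriction, whose short proof we include.

\begin{lemma}[{See \cite{Li}, \cite{Mu}, \cite[Corollary 6.8]{Dao}}]\label{lem:upper}
Let $O$ be the quotient of a regular local ring containing a field by a regular sequence of length $c\geq1$. Let $M$ and $N$ be $O$-modules, with $M$ of finite projective dimension. If $\Tor^O_i(M,N)=0$ for $a\leq i\leq a+c-1$, where $a\geq1$, then $\Tor^O_i(M,N)=0$ for all $i\geq a$.
\end{lemma}

\begin{proof}
The case $c=1$ is Lichtenbaum's theorem on hypersurfaces \cite{Li}. For $c\geq2$, write $O=O'/(f)$, where $O'$ is defined by the first $c-1$ members of the sequence. Then $M$ has finite projective dimension over $O'$. The change of rings sequence for the pair $(M,N)$ reads
\[
\Tor^O_{i-1}\to\Tor^{O'}_i\to\Tor^O_i\to\Tor^O_{i-2}.
\]
It shows that $\Tor_i^{O'}=0$ for $a+1\leq i\leq a+c-1$. By induction, the same holds for all $i\geq a+1$. So $\Tor_i^O$ embeds in $\Tor^O_{i-2}$ for $i\geq a+2$,and we are done because $\Tor_a^O=\Tor^O_{a+1}=0$.
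\end{proof}

The second lemma passes from complexes to modules. Its ingredients are standard: the transpose of a syzygy, and a hull of finite projective dimension. Bergh \cite{Be} observed earlier that, for such questions over complete intersections, one can arrange for both modules to have finite projective dimension.

\begin{lemma}\label{lem:modules}
Let $p\geq1$ and $n\geq c+p$. There is an $R_\m$-module $M$ of projective dimension $p$ with the following property. For every $P\in\D$ there is an $R_\m$-module $N$ of finite projective dimension such that
\[
\Tor_i^{R_\m}(M,N)\cong\Hom_k(T_{p-i}(P),k)\qquad\text{for all }i\geq1 .
\]
\end{lemma}

\begin{proof}
Let $F$ be a minimal free resolution of $B_\m$ over $R_\m$, and let $(-)^*$ denote the dual into $R_\m$. The ring $R_\m$ is Cohen--Macaulay, and $\dim R_\m-\dim B_\m=n-c\geq p$. Hence $\Ext^l(B_\m,R_\m)=0$ for $l<p$. So the complex
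\[
G:\qquad0\to F_0^*\to F_1^*\to\dots\to F_p^*\to0,
\]
with $F_p^*$ in degree $0$, is a minimal free resolution of a module $M$ of projective dimension $p$.

By Fact 1, we may regard $P$ as a complex of $R$-modules. Let $D=\Hom_k(P,k)_\m$. Its homology has finite length and lies in degrees $\leq0$, so after truncating we may assume that $D_i=0$ for $i>0$. By adjunction,
\[
H^l(\Hom(F,D))\cong\Hom_k(T_l(P),k).
\]
The surjection $\Hom(F,D)\to\Hom(F_{\leq p},D)$ has kernel $\Hom(F_{>p},D)$, which lies in cohomological degrees greater than $p$. So it is an isomorphism on $H^l$ for $l\leq p-1$. Since $\Hom(F_{\leq p},D)$ is a shift of $G\otimes D$, we get
\[
H_i(G\otimes D)\cong\Hom_k(T_{p-i}(P),k)\qquad(i\geq1).
\]

Let $Y\to D$ be a quasi-isomorphism, where $Y$ is a bounded below complex of finitely generated free modules. The quotient complex $Y_{\geq0}$ is a free resolution of $N_0=\coker(Y_1\to Y_0)$. The complex $G\otimes Y_{<0}\simeq M\otimes Y_{<0}$ has no homology in degrees $\geq0$. Therefore $\Tor_i(M,N_0)\cong H_i(G\otimes D)$ for $i\geq1$.

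Finally, $R_\m$ is Gorenstein. By Auslander and Buchweitz \cite{AB}, there is an exact sequence $0\to N_0\to N\to W\to0$ in which $N$ has finite projective dimension and $W$ is maximal Cohen--Macaulay or zero. Such a module $W$ is a syzygy of arbitrarily high order, so $\Tor_i(M,W)=0$ for $i\geq1$. Hence $\Tor_i(M,N)\cong\Tor_i(M,N_0)$ for $i\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is clear that (c) implies (b). After completing the ring, Lemma~\ref{lem:upper} shows that (b) implies (a).

Assume (a), and let $n\geq c+\max\{p,2\}$. As the $f_j$ are quadrics, $R_\m$ is a complete intersection of codimension $c$. By the Jacobian criterion, $R$ is smooth outside the locus where $u=0$ and the matrix $(g_{ji})$ has rank less than $c$. That locus has codimension $2(n-c)+1\geq5$ in $R$. A local complete intersection which is regular in codimension $3$ is factorial \cite[Expos\'e XI]{Gr}, so $R_\m$ is factorial.

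If $p=0$, take $M=N=R_\m$. Otherwise, let
\[
J=\{\,l\mid1\leq l\leq p-1,\ p-l\notin\Pi\,\}.
\]
By (a), the set $J$ does not contain $c$ consecutive integers. Let $P$ be given by Theorem~\ref{thm:complex}, and let $M$ and $N$ be given by Lemma~\ref{lem:modules}. For $1\leq i\leq p$, we have $\Tor_i(M,N)\neq0$ if and only if $p-i\notin J$, that is, if and only if $i\in\Pi$. For $i>p$ the module $\Tor_i(M,N)$ is zero. Since $\Tor_p(M,N)\neq0$, both modules are nonzero, so $M\otimes N\neq0$. Thus $\Pi(M,N)=\Pi$.
\end{proof}

\begin{cor}[The bound $c$ is sharp]\label{cor:sharp}
For every field $k$ and every $c\geq2$, there are modules $M$ and $N$ of finite projective dimension, over a factorial complete intersection of codimension $c$ with residue field $k$, such that
\[
\Tor_1(M,N)=\dots=\Tor_{c-1}(M,N)=0\quad\text{and}\quad\Tor_c(M,N)\neq0 .
\]
Consequently there is no integer $r$ such that, for modules of finite projective dimension over all complete intersections, $r$ consecutive vanishing Tor modules force all later ones to vanish.
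\end{cor}

\begin{proof}
Take $\Pi=\{0,c\}$ in Theorem~\ref{thm:main}.
\end{proof}

\noindent\emph{Note:} In characteristic $p>0$, Epstein's theorem on Koszul complexes \cite[Theorem 5.2]{Ep} assumes that homology vanishes up to tight closure after every Frobenius power. The functors $\Phi_b$ act on only one of our two modules, and we make no claim that the gaps constructed here persist under Frobenius. We do not know whether finite free resolutions over a complete intersection are rigid in that stable sense.

\section{Comparison with depth conditions on tensor products}\label{sec:serre}

We say that a module $L$ over a local ring $O$ satisfies $(S_r)$ if $\depth L_\p\geq\min\{r,\dim O_\p\}$ for every prime $\p$. Over a hypersurface, rigidity is the means by which Huneke and Wiegand \cite{HW} deduce the vanishing of Tor from the condition $(S_2)$ on a tensor product. Criteria of this kind in higher codimension ask for Serre conditions that grow with the codimension; see \cite{HJW,CW}. Long gaps show that some growth is necessary, even when both modules have finite projective dimension.

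\begin{prop}
For every $c\geq2$ there are modules $M$ and $N$ of finite projective dimension, over a factorial complete intersection of codimension $c$, such that $M$, $N$ and $M\otimes N$ all satisfy $(S_{c-1})$, and yet $\Tor_1(M,N)\neq0$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:main}, there are modules $M_0$ and $N_0$ of finite projective dimension over such a ring with
\[
\Pi(M_0,N_0)=\{0,1,\dotsc,c-1\}\cup\{2c-1\}.
\]
Let $M$ and $N$ be their $(c-1)$st syzygies, which satisfy $(S_{c-1})$. For $i\geq1$ we have $\Tor_i(M_0,N)\cong\Tor_{i+c-1}(M_0,N_0)$. This is zero for $1\leq i\leq c-1$ and nonzero for $i=c$. Hence $\Tor_1(M,N)\cong\Tor_c(M_0,N)\neq0$.

Moreover, if $G$ is the free resolution of $M_0$ used to define $M$, then
\[
0\to M\otimes N\to G_{c-2}\otimes N\to\dots\to G_0\otimes N\to M_0\otimes N\to0
\]
is exact. The depth lemma gives $\depth(M\otimes N)_\p\geq\min\{c-1,\depth N_\p\}$ for every prime $\p$, so $M\otimes N$ satisfies $(S_{c-1})$.
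\end{proof}

\end{document}
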